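# Spectrum and Conformal Bootstrap of Compactified Imaginary Toda Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We carry out the spectral analysis of the Hamiltonian of compactified imaginary Toda theory, for every complex simple Lie algebra. Its generalized eigenvectors are complete and carry two commuting actions of the $W$-algebra. Its largest Jordan block has size exactly $1+\#\{\beta>0:\frac{\gamma^2}{2}\langle\rho,\beta\rangle\notin\mathbb Z\}$, which at small coupling is one more than the number of positive roots. The proof identifies the real-time evolution across a causal diamond with the Casimir element of a small quantum group. We deduce a convergent bootstrap expansion on every closed surface, with a sharp bound on the powers of logarithms.

## 1. Introduction

### 1.1. Logarithmic conformal field theory

The conformal bootstrap computes a correlation function by cutting the surface into pairs of pants and expanding, on each cut, in eigenvectors of the Hamiltonian. For Liouville theory this is a theorem [GKRV], and its proof rests on self-adjointness. In a non-unitary theory the Hamiltonian may have Jordan blocks, and a block of size $d+1$ produces the $d$-th power of a logarithm [Gu].

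Most of what is known about such blocks is algebraic and concerns rank one. Blocks of size two and three occur for the triplet vertex algebras [AM1, AM2]. Feigin, Gainutdinov, Semikhatov and Tipunin [FGST] related $e^{2\pi\mathrm iL_0}$ in the $(1,p)$ models to the ribbon element of a small quantum group, and a similar correspondence was proposed in higher rank [FT].

Guillarmou, Kupiainen and Rhodes [GKR] constructed a path integral, compactified imaginary Liouville theory, and predicted that its Hamiltonian has Jordan blocks. Xiao and Xie [XX] identified the generators of its semigroup of annuli and proved the Virasoro Ward identities. They point out that the expected bootstrap formula has poles, and they announce a treatment of the four-point function under an irrationality assumption that avoids them.

Yao [Y] extended the path integral and Segal's gluing axioms to higher rank. That paper proposes as the next problem the spectrum of the Hamiltonian, the action of the $W$-algebra and the bootstrap. We address these three questions. We know of no earlier spectral result for this theory in rank at least two.

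### 1.2. Compactified imaginary Toda CFT

Let $\mathfrak g$ be a complex simple Lie algebra of rank $r$, with simple roots $e_1,\dots,e_r$ in the Euclidean space $\mathfrak a$. Long roots have $|\beta|^2=2$. The field $\Phi$ takes values in a torus $\mathfrak a/2\pi\Lambda$, and the action is
$$
\frac1{4\pi}\int_\Sigma\Big(|d\Phi|_g^2+\mathrm iK_g\langle Q,\Phi\rangle+4\pi\sum_{i=1}^r\mu_ie^{\mathrm i\gamma\langle e_i,\Phi\rangle}\Big)d\mathrm v_g,\qquad Q=\gamma\rho-\tfrac2\gamma\rho^\vee .
$$
The central charge is $\mathbf c=r-6|Q|^2$. Throughout we assume
$$
0<\gamma^2<1,\qquad \mu_i\in\mathbb C\setminus\{0\},\qquad \gamma e_1,\dots,\gamma e_r,\ Q\in\Lambda^*. \tag{1.1}
$$
Then $k:=2/\gamma^2>2$ is rational. The lattice used in [Y] is $\Lambda_\gamma$, whose dual is spanned by the $\gamma e_i$. For this lattice $k$ is an integer.

A boundary field has the form $c+m\theta+\varphi(\theta)$, with $c\in\mathfrak a/2\pi\Lambda$, $m\in\Lambda$ and $\varphi$ the free field on the circle. The state space $\mathcal H$ is the $L^2$ space of such fields. The semigroup of annuli is generated, up to an additive constant, by
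$$
H=H_0+V,\qquad H_0=-\tfrac12\Delta_c+\tfrac12|m|^2+\mathbf N,\qquad V=\sum_i\mu_i\int_0^{2\pi}e^{\mathrm i\gamma\langle e_i,c+m\theta\rangle}{:}e^{\mathrm i\gamma\langle e_i,\varphi(\theta)\rangle}{:}\,d\theta ,
$$
where $\mathbf N$ is the level operator (see Section 3). Define
$$
d:=\#\{\beta>0:\ \langle\rho,\beta\rangle\notin k\mathbb Z\}, \tag{1.2}
$$
where $\beta$ runs over the positive roots, and put $\Delta_\alpha=\langle\frac\alpha2,\frac\alpha2-Q\rangle$.

**Theorem 1.1.** *Assume (1.1). Then the following hold.*

**(i) Spectrum.** *$H$ has compact resolvent and the same eigenvalues as $H_0$, with the same algebraic multiplicities. Let $\Pi_E$ be the Riesz projection at $E$, let $\mathcal H_E$ be its range, and set $\mathcal N_E=(H-E)\Pi_E$. For $\operatorname{Re}t>0$,*
$$
e^{-tH}=\sum_Ee^{-tE}e^{-t\mathcal N_E}\Pi_E, \tag{1.3}
$$
*with absolute convergence in trace norm. In particular $\mathcal H_{\rm fin}=\bigoplus_E\mathcal H_E$ is dense.*

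**(ii) Jordan blocks.** *The largest Jordan block of $H$ has size exactly $d+1$. More precisely, $\mathcal N_E^{d+1}=0$ for every $E$, and $\mathcal N_E^d\ne0$ for infinitely many $E$.*

**(iii) $W$-symmetry.** *$\mathcal H_{\rm fin}$ carries two commuting actions of the $W$-algebra of $\mathfrak g$ with central charge $\mathbf c$, and $H=L_0+\tilde L_0+\frac12|Q|^2$. It has a filtration whose associated graded module is the sum of the Fock modules $\pi_{\alpha+m}\otimes\pi_{\alpha-m}$ over $\alpha\in\Lambda^*$ and $m\in\Lambda$.*

**(iv) Bootstrap.** *Let $\Lambda=\Lambda_\gamma$. Take a closed surface with insertions as in [Y, Theorem 1.1] and cut it along $M$ disjoint analytic curves, for instance into pairs of pants. Let $\Sigma_\xi$ be obtained by inserting in the $j$-th cut a flat cylinder of length $-\log|\xi_j|$ and twist $\arg\xi_j$. Then, whenever $0<|\xi_j|<1$ for all $j$,*
$$
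\langle V_{(\boldsymbol\alpha,\mathbf m)}\rangle_{\Sigma_\xi}=\sum_{\boldsymbol\Delta,\tilde{\boldsymbol\Delta}}\ \sum_{\mathbf l\in\{0,\dots,d\}^M}\mathcal C_{\boldsymbol\Delta,\tilde{\boldsymbol\Delta},\mathbf l}\prod_{j=1}^M\xi_j^{\Delta_j-\frac{\mathbf c}{24}}\,\bar\xi_j^{\,\tilde\Delta_j-\frac{\mathbf c}{24}}\,\frac{(\log|\xi_j|)^{l_j}}{l_j!}, \tag{1.4}
$$
*with absolute convergence. Each pair $(\Delta_j,\tilde\Delta_j)$ runs over the values $(\Delta_{\alpha+m}+n,\Delta_{\alpha-m}+\tilde n)$ with $n,\tilde n\in\mathbb N_0$. Each coefficient is a finite linear combination of products of the amplitudes of the pieces, evaluated on generalized eigenvectors. These values are finite parts of Coulomb gas integrals.*

**(v) Sharpness.** *If $\Lambda=\Lambda_\gamma$ and $r\ge2$, then some purely electric correlation function on the sphere, cut along one circle, has a non-zero term with $l=d$ in (1.4).*

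Since $\langle\rho,\beta\rangle\le h^\vee-1$, the number $d$ counts all positive roots when $k>h^\vee-1$. Thus the largest block has size $4$ for $\mathfrak{sl}_3$ at every allowed coupling, and size $121$ for $E_8$ when $k>29$. For $\mathfrak{sl}_n$ and integer $k$, one has $d=\binom n2-\sum_{j\ge1}\max(n-jk,0)$.

**Remark 1.2.** We comment on the proof.

1. The main point is (ii). We continue $e^{-tH}$ to imaginary $t$ and tile the Lorentzian cylinder by causal diamonds. The evolution across one diamond turns out to be the Casimir element of the small quantum group at $q=e^{\mathrm i\pi/k}$. We then compute its order of nilpotency with a trace formula.
2. Several ideas come from earlier work. Screening operators satisfy quantum group relations [BMP, Le]. Ordered exponentials of chiral screening currents give $R$-matrices [BLZ, RT]. The quantum Casimir is classical [Lu]. Deformation of weights is the method of [AJS], and the weights in our trace formula are the modified dimensions of [GP]. The triangularity behind (i) goes back to Gasymov [Ga] in one dimension.
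3. Parts (i)–(iii) do not use the gluing theorem of [Y]. Parts (iv) and (v) do.

### 1.3. Future directions

- **Higher-spin Ward identities.** We do not prove Ward identities for the amplitudes, so (1.4) is not regrouped into $W$-conformal blocks. For Coulomb gas correlation functions such identities are studied in [C].
- **Structure constants.** We give no closed formula for the coefficients in (1.4).
- **The full Jordan form.** We determine the largest block, but not the number of blocks of each size at a given eigenvalue.

**Organization of the paper.** Section 2 fixes notation and states the results we quote. Section 3 proves (i). Section 4 reduces (ii) to an algebraic problem, which Section 5 solves. Section 6 proves (iii), and Section 7 proves (iv) and (v). The appendix contains a lemma on principal values.

## 2. Preliminary background and notations

### 2.1. Lie-theoretic conventions

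Let $\mathsf R$ be the root lattice, $\mathsf R_+=\sum_i\mathbb N_0e_i$, and let $\omega_i$ be the fundamental weights. Recall that $\langle\rho,e_i\rangle=\frac12|e_i|^2$ and $\langle\rho^\vee,e_i\rangle=1$. Write $q^x=e^{\mathrm i\pi x/k}$. Let $\ell_\beta$ be the order of the root of unity $q^{|\beta|^2}$, and put $\ell_i=\ell_{e_i}$ and $\nu_0=\sum_{\beta>0}(\ell_\beta-1)\beta$.

The reflection in $e_i$ permutes the other positive roots. Hence $\langle\nu_0,e_i\rangle=(\ell_i-1)|e_i|^2$, and so
$$
q^{\langle\nu_0+e_i,e_i\rangle}=1. \tag{2.1}
$$
We fix an even integer $D>0$ such that $D|P|^2,\ D|m|^2\in4\mathbb Z$ for all $P\in\Lambda^*$ and $m\in\Lambda$.

**Lemma 2.1.** *If $x=\sum_ix_i\omega_i$ with integers $x_i\ge1$, then $\#\{\beta>0:\langle x,\beta\rangle\notin k\mathbb Z\}\le d$.*

*Proof.* By Weyl's formula, $\prod_{\beta>0}\sin(y\langle x,\beta\rangle)/\sin(y\langle\rho,\beta\rangle)$ is a specialization of the character with highest weight $x-\rho$. It is therefore entire in $y$. Compare the numbers of vanishing factors at $y=\pi/k$. ∎

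### 2.2. Hilbert space and free fields

We have $\mathcal H=\bigoplus_{P\in\Lambda^*,m\in\Lambda}\mathcal F_{P,m}$. Here $\mathcal F_{P,m}$ consists of the functions $e^{\mathrm i\langle P,c\rangle}F(\varphi)$ supported on winding $m$, with $F$ in the Gaussian space $\mathcal F$. In terms of $\mathfrak a$-valued oscillators,
$$
\varphi(\theta)=\sum_{l\ge1}\frac{a_le^{-\mathrm il\theta}+a_l^*e^{\mathrm il\theta}+\tilde a_le^{\mathrm il\theta}+\tilde a_l^*e^{-\mathrm il\theta}}{\sqrt{2l}},\qquad \mathbf N=\sum_{l\ge1}l\,(a_l^*\cdot a_l+\tilde a_l^*\cdot\tilde a_l).
$$
On $\mathcal F_{P,m}$ we have $H_0=\frac12|P|^2+\frac12|m|^2+\mathbf N$, so the spectrum of $H_0$ lies in $\frac2D\mathbb N_0$. A *free state* is an eigenvector $v$ of $H_0$ lying in one $\mathcal F_{P,m}$. We denote its eigenvalue by $E_v$, and the span of all free states by $\mathcal F^\circ$.

The *height* is the operator $\mathsf h=\langle P,\rho^\vee\rangle/\gamma$. The potential $V$ raises the height by one and commutes with the generator $\mathbf J$ of rotations. It preserves each *sector*, by which we mean the sum of the $\mathcal F_{P,m}$ with $m$ fixed and $P$ in one coset of $\gamma\mathsf R$.

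Set
$$
\mathbf V_i(s,\theta)=e^{sH_0}e^{\mathrm i\gamma\langle e_i,c+m\theta\rangle}{:}e^{\mathrm i\gamma\langle e_i,\varphi(\theta)\rangle}{:}\,e^{-sH_0}.
$$
Let $v\in\mathcal F_{P,m}$ and $u\in\mathcal F_{P+\gamma\nu,m}$ be free states, with $\nu=e_{i_1}+\dots+e_{i_n}$. For $\operatorname{Re}s_1<\dots<\operatorname{Re}s_n$, Wick's formula gives
$$
\langle u,\mathbf V_{i_n}(s_n,\theta_n)\cdots\mathbf V_{i_1}(s_1,\theta_1)v\rangle=f_{u,v}\prod_aw_a^{h_a-h_{a-1}}\tilde w_a^{\tilde h_a-\tilde h_{a-1}}\prod_{a<b}\Big(1-\frac{w_a}{w_b}\Big)^{g_{ab}}\Big(1-\frac{\tilde w_a}{\tilde w_b}\Big)^{g_{ab}}. \tag{2.2}
$$
Here
$$
w_a=e^{s_a+\mathrm i\theta_a},\quad \tilde w_a=e^{s_a-\mathrm i\theta_a},\quad g_{ab}=\frac{\langle e_{i_a},e_{i_b}\rangle}{k},\quad h_a,\tilde h_a=\tfrac14\big|P+\gamma(e_{i_1}+\dots+e_{i_a})\pm m\big|^2.
$$
The factor $f_{u,v}$ is the matrix element of the normally ordered product. It is a polynomial in the coordinates of the power sums $\sum_aw_a^le_{i_a}$ and $\sum_a\tilde w_a^le_{i_a}$, $l\ne0$. When $u$ and $v$ run over the oscillator monomials, the leading term of $f_{u,v}$ runs over all monomials in these coordinates. Hence the $f_{u,v}$ span all such polynomials.

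We will use Onsager's inequality (see [JSW]).

**Lemma 2.2.** *Let $w_1,\dots,w_n$ be distinct points of a fixed bounded set, $n\geq2$, and let $\varrho_a=\min_{b\ne a}|w_a-w_b|$. Then*
$$
\prod_{a<b}|w_a-w_b|^{g_{ab}}\le C\prod_a\varrho_a^{-1/k}.
$$
*The right side is integrable on $(S^1)^n$, and its square is locally integrable on $\mathbb C^n$.*

*Proof.* Spread the charge $e_{i_a}$ uniformly on the circle of radius $\varrho_a/2$ about $w_a$. For large $R$ the kernel $\log(R/|w-w'|)$ is positive definite on the region containing these circles. Positivity of the energy, together with $g_{aa}\le2/k$, gives the inequality.

On $S^1$, the right side is at most a constant times the product of the gaps between consecutive points, each raised to the power $-2/k>-1$. On $\mathbb C$, use $\varrho_a^{-2/k}\le\sum_{b\neq a}|w_a-w_b|^{-2/k}$ and integrate out the trees of the resulting graphs. The remaining cycles are finite because $|w|^{-2/k}$ is locally square integrable. ∎

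### 2.3. Amplitudes

For $\Lambda=\Lambda_\gamma$ we use the following results of [Y].

- The imaginary chaos has all exponential moments (Proposition 3.2).
- A surface with $b$ boundary circles, an admissible metric and insertions satisfying $\langle\alpha_j-Q,e_i\rangle>0$ for all $i,j$ has an amplitude in $\mathcal H^{\otimes b}$ (Definition 6.11 and Proposition 6.13).
- Gluing two circles contracts amplitudes, up to a universal constant, with the bilinear form $(u,v)=\int uv$ on $\mathcal H$ (Proposition 6.14).

### 2.4. The small quantum group

Let $\mathfrak B=\bigoplus_{\nu\in\mathsf R_+}\mathfrak B_\nu$ be the Nichols algebra with generators $S_i$ and braiding $q^{\langle e_i,e_j\rangle}$. This is the free algebra modulo the kernel of the quantum symmetrizer. Since $k>2$, each $\ell_i$ exceeds $-2\langle e_i,e_j\rangle/|e_i|^2$. So $\mathfrak B$ is of Cartan type, with the Cartan matrix of $\mathfrak g$. We quote three facts.

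**(B1)** The Hilbert series is ([H]; see also [HY, Section 2])
$$
\mathcal S(x):=\sum_\nu\dim\mathfrak B_\nu\,q^{2\langle x,\nu\rangle}=\prod_{\beta>0}\frac{1-q^{2\ell_\beta\langle x,\beta\rangle}}{1-q^{2\langle x,\beta\rangle}}. \tag{2.3}
$$
In particular, the top component $\mathfrak B_{\nu_0}$ is spanned by one element $T$.

**(B2)** The product $\mathfrak B_\nu\times\mathfrak B_{\nu_0-\nu}\to\mathbb CT$ is a perfect pairing [AG].

**(B3)** The Drinfeld double [HY] has generators $\mathsf E_i,\mathsf F_i,\mathsf K_i^{\pm1},\mathsf L_i^{\pm1}$ with $[\mathsf E_i,\mathsf F_j]=\delta_{ij}(\mathsf K_i-\mathsf L_i)$, and it has a triangular decomposition. Its two halves are the images of $\mathfrak B$ under the injective homomorphism $a\mapsto a^+$, $S_i\mapsto\mathsf E_i$, and the injective anti-homomorphism $a\mapsto a^-$, $S_i\mapsto\mathsf F_i$.

Let $v$ be a highest weight vector on which $\mathsf K_i=\mathsf L_i^{-1}=q^{\langle x-\rho,e_i\rangle}$. In degree $\nu_0$, the Shapovalov determinant formula of [HY] says that $T^+T^-v$ is a non-zero constant times
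$$
\prod_{\beta>0}\prod_{j=1}^{\ell_\beta-1}\big(q^{\langle x+\rho,\beta\rangle}-q^{j|\beta|^2-\langle x-\rho,\beta\rangle}\big)\,v.
$$
After rescaling $T$, this reads
$$
T^+T^-v=\mathsf s(x)v,\qquad \mathsf s(x):=q^{-\langle x,\nu_0\rangle}\mathcal S(x). \tag{2.4}
$$

## 3. The Hamiltonian

### 3.1. A form bound

**Lemma 3.1.** *For $\sigma\in(\gamma^2,1)$, the form $(1+\mathbf N)^{-\sigma/2}V(1+\mathbf N)^{-\sigma/2}$ is bounded on $\mathcal H$.*

*Proof.* Let $b=\gamma e_i$, so that $|b|^2\le2\gamma^2$. Consider the form $Z=\int f(\theta){:}e^{\mathrm i\langle b,\varphi(\theta)\rangle}{:}\,d\theta$ on $\mathcal F$, with $|f|\le1$. We claim that
$$
\|e^{-\delta'\mathbf N}Ze^{-\delta\mathbf N}\|\le C(\delta\delta')^{-\gamma^2/2},\qquad 0<\delta,\delta'\le1. \tag{3.1}
$$
The lemma follows, because $(1+\mathbf N)^{-\sigma/2}$ is a multiple of $\int_0^\infty\delta^{\sigma/2-1}e^{-\delta(1+\mathbf N)}d\delta$. Taking adjoints, we may assume $\delta'\le\delta$.

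The operators $e^{-s\mathbf N}$ form the Markov semigroup of the stationary Ornstein–Uhlenbeck field $\varphi_s(\theta)$. Its components have covariance $G=-\log|1-e^{-|s-s'|+\mathrm i(\theta-\theta')}|$. Put $t=2\delta+2\delta'\le4\delta$. For $s\le s'$, the conditional mean of the field given $(\varphi_0,\varphi_t)$ has covariance
$$
G^{\rm h}=\sum_{l\ge1}\frac{\cos l(\theta-\theta')}l\,\eta_l,\qquad \eta_l=e^{-l(s'-s)}\Big(1-\frac{(1-e^{-2ls})(1-e^{-2l(t-s')})}{1-e^{-2lt}}\Big).
$$
For $s,s'\in[\delta,t-\delta]$ we have $|\eta_l-1|\le Cl\delta$ and $0\le\eta_l\le2e^{-2l\delta}$. Hence $\sum_l|\eta_l-e^{-l\delta}|/l\le C$. It follows that $G^{\rm h}=-\log(\delta+\vartheta)+O(1)$, where $\vartheta$ is the distance between $\theta$ and $\theta'$ on the circle.

Take $z=(\delta,\theta)$ and $z'=(t-\delta,\theta')$. The conditional expectation of ${:}e^{-\mathrm i\langle b,\varphi(z)\rangle}{:}\,{:}e^{\mathrm i\langle b,\varphi(z')\rangle}{:}$ has the deterministic modulus
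$$
e^{|b|^2[G(z,z')-G^{\rm h}(z,z')+\frac12G^{\rm h}(z,z)+\frac12G^{\rm h}(z',z')]}\le C\Big(\frac{\delta+\vartheta}{\delta(\delta'+\vartheta)}\Big)^{|b|^2}\le C\big(\delta^{-2\gamma^2}+(\delta'\vartheta)^{-\gamma^2}\big).
$$
Its integral over $\theta,\theta'$ is at most $C(\delta\delta')^{-\gamma^2}$. Therefore, pointwise,
$$
|e^{-\delta\mathbf N}Z^*e^{-2\delta'\mathbf N}Ze^{-\delta\mathbf N}F|\le C(\delta\delta')^{-\gamma^2}e^{-t\mathbf N}|F|,
$$
which proves (3.1). The computation is justified by truncating the Fourier series of $\varphi$, since for fixed $\delta,\delta'$ all the series involved converge uniformly. ∎

Thus $V$ has relative form bound zero with respect to $H_0$. We define $H$ as the form sum [K, Chapter VI]. It is m-sectorial with arbitrarily small angle and has compact resolvent. The semigroup $e^{-tH}$ is holomorphic in $\operatorname{Re}t>0$.

### 3.2. Proof of Theorem 1.1(i)

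Write $V=A\hat VA$, with $A=(1+H_0)^{\sigma/2}$ and $\hat V$ bounded. Put $R_0(z)=(H_0-z)^{-1}$, $Y=A^2R_0(z)$ and $\langle z\rangle=2+|z|$. For large negative $z$,
$$
(H-z)^{-1}=\sum_{n\ge0}(-1)^nA^{-1}Y(\hat VY)^nA^{-1}. \tag{3.2}
$$

Suppose that $z$ is at distance at least $\eta$ from the spectrum of $H_0$. Then $\|Y\|\le C_\eta\langle z\rangle$. Since $H_0\ge C^{-1}\mathsf h^2$, we also have $\|Y\|\|\hat V\|\le\frac12$ on each subspace of height $h$ with $h^2\ge C'\langle z\rangle$.

In the $n$-th term of (3.2), the factors $Y$ act at $n+1$ consecutive heights. Only $O(\langle z\rangle^{1/2})$ of these heights can violate $h^2\ge C'\langle z\rangle$. So the series converges for all $z$ outside the spectrum of $H_0$, and
$$
\|(H-z)^{-1}\|\le\exp\big(C_\eta\langle z\rangle^{1/2}\log\langle z\rangle\big). \tag{3.3}
$$

The projection $\Pi_E$ is a contour integral over $|z-E|=1/D$. It depends continuously on $\mu\in\mathbb C^r$, so its rank is $\dim\ker(H_0-E)\le e^{C\langle E\rangle^{1/2}}$. With (3.3) we obtain the trace norm bound
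$$
\|\mathcal N_E^l\Pi_E\|_1\le D^{-l}\exp\big(C\langle E\rangle^{1/2}\log\langle E\rangle\big). \tag{3.4}
$$

For $t>0$, write $e^{-tH}$ as a contour integral over the boundary of an angular region containing the numerical range. Close the contour by vertical segments $\operatorname{Re}z=(2j+1)/D$. By (3.3) their contribution tends to zero, which gives (1.3). By (3.4) and analyticity, (1.3) holds for $\operatorname{Re}t>0$. Density of $\mathcal H_{\rm fin}$ follows by letting $t\to0$. ∎

By (3.2), if $v$ is a free state of energy $E$, then $\Pi_Ev$ equals $v$ plus terms of greater height. Hence $\Pi_E$ maps $\ker(H_0-E)$ isomorphically onto $\mathcal H_E$. In particular, the heights occurring in $\mathcal H_E$ are bounded below.

### 3.3. The amplitude of a cylinder

We have $\|Ae^{-sH_0}A\|\le Ce^ss^{-\sigma}$ with $\sigma<1$. So the Dyson series converges in norm. Its Laplace transform is (3.2), so its sum is $e^{-tH}$. Between free states as in (2.2), only the order $n=\langle\nu,\rho^\vee\rangle$ contributes. For $\operatorname{Re}t>0$ this gives
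$$
\langle u,e^{-tH}v\rangle=e^{-tE_u}(-t)^n\sum_{i_1,\dots,i_n}\mu_{i_1}\cdots\mu_{i_n}\int_{0<\lambda_1<\dots<\lambda_n<1}\int\langle u,\mathbf V_{i_n}(t\lambda_n,\theta_n)\cdots\mathbf V_{i_1}(t\lambda_1,\theta_1)v\rangle\,d\theta\,d\lambda. \tag{3.5}
$$

**Proposition 3.2.** *For $\Lambda=\Lambda_\gamma$, the amplitude of the flat cylinder of length $t$ and twist $\vartheta$ is the kernel of $(\sqrt2\pi)^re^{rt/12}e^{-tH}e^{\mathrm i\vartheta\mathbf J}$.*

*Proof.* The curvature terms vanish, and the twist only rotates one boundary value. So we may take $\vartheta=0$.

For $\mu=0$ the statement is the free field computation of [GKRV, Section 6] in each coordinate. The sum over relative cohomology periodizes the heat kernel in $c$, and the winding form contributes $e^{-t|m|^2/2}$.

For general $\mu$, pair the amplitude with two free states and expand the exponential of the chaos, using its exponential moments. The zero mode selects one order. The corresponding moment is the integral of (2.2), which converges absolutely by Lemma 2.2 and equals (3.5). ∎

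## 4. Real-time evolution

In Sections 4 and 5 we fix a sector. We label its components by $p=(P+m)/\gamma$, which runs over a coset $p_0+\mathsf R$.

### 4.1. An algebra of integrands

A *configuration* $X$ is a finite subset of $(0,2\pi)$ whose points carry colours $i\in\{1,\dots,r\}$. Its degree is the sum of the corresponding $e_i$. Functions of configurations form an associative algebra under the product
$$
(\phi\phi')(X)=\sum_{X=X_1\sqcup X_2}\phi(X_1)\phi'(X_2)\prod_{(x,i)\in X_1}\ \prod_{(x',j)\in X_2}q^{\frac12\langle e_i,e_j\rangle\operatorname{sgn}(x-x')}.
$$
Let $\delta_{x,i}$ be the indicator function of the one-point configuration $(x,i)$. All sums of functions below are pointwise, and have finitely many non-zero terms at each configuration.

Put $S_i=\sum_x\delta_{x,i}$. Up to a factor depending only on its degree, $S_{i_1}\cdots S_{i_n}$ is the quantum symmetrization of the word $i_1\dots i_n$. So the $S_i$ generate a copy of $\mathfrak B$. This is Rosso's shuffle realization [Ro].

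Functions of pairs $(X,Y)$ are multiplied by the same rule in each variable. Let $\mathcal K$ be the algebra of matrices $Z=(Z_{p',p})$ of the following kind. The entry $Z_{p',p}$ vanishes unless $\nu=p'-p\in\mathsf R_+$. In that case it is a bounded measurable function of pairs of configurations of degree $\nu$.

A function of pairs $(X,Y)$ of equal degree defines a matrix whose entries depend only on $p'-p$. A function of $p$ defines a diagonal matrix. We set
$$
K(p)=q^{-|p|^2}=e^{-\frac{\mathrm i\pi}2|P+m|^2},\qquad\text{so that}\quad K^D=1.
$$

### 4.2. Ordered exponentials

The Lorentzian cylinder has light-cone coordinates $(s+\theta,s-\theta)$, defined modulo $(2\pi,-2\pi)$. Outside a null set, each point has unique coordinates $(x+2\pi j,y)$ with $x,y\in(0,2\pi)$ and $j\in\mathbb Z$. We write $\mathfrak p=(j,x,y)$. Its time is $s=\pi j+\frac12(x+y)$. The points with a given $j$ form a causal diamond $\Diamond_j$.

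Define
$$
\mathcal V_i(\mathfrak p)=-K^{-j}(\delta_{x,i}\otimes\delta_{y,i})K^j\in\mathcal K,\qquad \mathcal V=\sum_i\mathcal V_i.
$$
Directly from the definitions,
$$
\mathcal V_{i'}(\mathfrak p')\mathcal V_i(\mathfrak p)=q^{\langle e_i,e_{i'}\rangle[2(j'-j)+\operatorname{sgn}(x'-x)+\operatorname{sgn}(y'-y)]}\,\mathcal V_i(\mathfrak p)\mathcal V_{i'}(\mathfrak p'). \tag{4.1}
$$
Both sides vanish if $x=x'$ or $y=y'$.

Let $\prec$ be the lexicographic order on $(j,x,y)$. For a region $R$ that is bounded in time, set
$$
\mathsf T(R)=\sum_{n\ge0}\ \sum_{\mathfrak p_1\prec\dots\prec\mathfrak p_n\text{ in }R}\mathcal V(\mathfrak p_n)\cdots\mathcal V(\mathfrak p_1).
$$
This matrix is unitriangular, hence invertible. Write $R_\tau=\{0<s<\tau\}$ and $\Theta=\mathsf T(\Diamond_0)$.

**Lemma 4.1.** *The matrix $\mathsf T(R)$ is unchanged if the points are ordered by time. For $\tau>\pi$ there are invertible $A_\tau,B\in\mathcal K$ such that*
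$$
\mathsf T(R_{\tau+\pi J})=K^{-J}A_\tau(K\Theta)^JB\qquad\text{for all }J\in\mathbb N_0.
$$

*Proof.* Suppose $\mathfrak p\prec\mathfrak p'$ but $s'\le s$. There are two possibilities: either $j'=j$, $x'\ge x$ and $y'\le y$, or $j'=j+1$, $x'<x$ and $y'<y$. In both cases the two factors commute by (4.1). This proves the first claim.

The region $R_{\tau+\pi J}$ consists, in lexicographic order, of three parts:

- the set $\Diamond_{-1}\cap\{s>0\}$;
- the full diamonds $\Diamond_0,\dots,\Diamond_{J-1}$;
- the translate by $j\mapsto j+J$ of $R_\tau\setminus\Diamond_{-1}$.

The translation $j\mapsto j+1$ acts by $Z\mapsto K^{-1}ZK$. So we may take $B=\mathsf T(\Diamond_{-1}\cap\{s>0\})$ and $A_\tau=\mathsf T(R_\tau\setminus\Diamond_{-1})$. ∎

### 4.3. Boundary values of the semigroup

For free states $v\in\mathcal F_{P,m}$ and $u\in\mathcal F_{P+\gamma\nu,m}$, with $\nu=\sum_i\nu_ie_i$, define
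$$
\mathcal I_{u,v}[Z]=\prod_i\Big(\frac{\mathrm i\mu_i}2\Big)^{\nu_i}\iint f_{u,v}\,\varpi_+(X)\varpi_-(Y)\,Z_{p+\nu,p}(X,Y)\,dX\,dY,
$$
$$
\varpi_\pm(X)=\prod_ae^{\frac{\mathrm i\gamma}2\langle P\pm m+\frac\gamma2\nu,\,e_{i_a}\rangle x_a}\prod_{a<b}|e^{\mathrm ix_a}-e^{\mathrm ix_b}|^{g_{ab}}.
$$
Here $dX$ is Lebesgue measure on configurations, and $f_{u,v}$ is evaluated at $w_a=e^{\mathrm ix_a}$, $\tilde w_a=e^{\mathrm iy_a}$. The integral converges by Lemma 2.2.

**Proposition 4.2.**

(a) *For $\tau>0$,*
$$
\lim_{\eta\downarrow0}\langle u,e^{-(\eta+\mathrm i\tau)H}v\rangle=e^{-\mathrm i\tau E_u}\,\mathcal I_{u,v}[\mathsf T(R_\tau)].
$$
*The matrix element is bounded for $0<\eta\le1$, locally uniformly in $\tau$.*

(b) *If $\mathcal I_{u,v}[Z]=0$ for all $u,v$, then $Z=0$ almost everywhere.*

*Proof.* (a) In (3.5) put $x_a=\tau\lambda_a+\theta_a$ and $y_a=\tau\lambda_a-\theta_a$. This is an invertible linear change of variables that does not depend on $\eta$. We have $w_a=e^{\eta\lambda_a}e^{\mathrm ix_a}$, so $|w_a-w_b|\ge|e^{\mathrm ix_a}-e^{\mathrm ix_b}|$, and likewise for $\tilde w$. By Lemma 2.2, the integrand is dominated by a fixed integrable function of the $x_a$ times one of the $y_a$. We may therefore set $\eta=0$ under the integral.

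For $x_a,x_b\in(0,2\pi)$ we have
$$
(1-e^{\mathrm i(x_a-x_b)})^{g_{ab}}=|e^{\mathrm ix_a}-e^{\mathrm ix_b}|^{g_{ab}}\,e^{\frac{\mathrm i}2g_{ab}(x_a-x_b)}\,q^{\frac12\langle e_{i_a},e_{i_b}\rangle\operatorname{sgn}(x_b-x_a)}.
$$
Moreover,
$$
h_a-h_{a-1}=\tfrac\gamma2\langle P+m,e_{i_a}\rangle+\sum_{b<a}g_{ab}+\tfrac12g_{aa}.
$$
Hence the factors of (2.2) in the variables $w$, other than $f_{u,v}$, multiply to $\varpi_+(X)\,(\delta_{x_n,i_n}\cdots\delta_{x_1,i_1})(X)$. The same holds for $\tilde w$, with $\varpi_-$ and $Y$.

Replacing $x_a$ by $x_a+2\pi j$ multiplies (2.2) by $e^{2\pi\mathrm ij(h_a-h_{a-1})}$. This is exactly the conjugation by $K^j$ in the definition of $\mathcal V_i$. Finally, each point carries the measure $-\mathrm i\tau\mu_i\,d\lambda\,d\theta=-\frac{\mathrm i\mu_i}2\,dx\,dy$.

Now collect all sequences of points with given projections $(X,Y)$. We obtain the time-ordered form of $\mathsf T(R_\tau)$, and Lemma 4.1 concludes.

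(b) The span of the $f_{u,v}$ is a self-conjugate unital algebra. It separates the points of the compact space $\big(\prod_i\mathrm{Sym}^{\nu_i}S^1\big)^2$. Apply the Stone–Weierstrass theorem, and note that $\varpi_\pm\ne0$ almost everywhere. ∎

**Proposition 4.3.** *For $j\ge1$, the operators $\mathcal N_E^j$ vanish on the sector for all $E$ if and only if $((K\Theta)^D-1)^j=0$.*

*Proof.* Let $\nabla F(t)=F(t+\mathrm i\pi D)-F(t)$. Since $e^{-\mathrm i\pi DE}=1$, formula (1.3) gives
$$
\nabla^je^{-tH}=\sum_Ee^{-tE}e^{-t\mathcal N_E}(e^{-\mathrm i\pi D\mathcal N_E}-1)^j\Pi_E. \tag{4.2}
$$
This vanishes on the sector exactly when all the $\mathcal N_E^j$ do. By Lemma 4.1 and Proposition 4.2(a), the boundary value of $\langle u,\nabla^je^{-tH}v\rangle$ at $t=\mathrm i\tau$, $\tau>\pi$, is
$$
e^{-\mathrm i\tau E_u}\,\mathcal I_{u,v}\big[A_\tau((K\Theta)^D-1)^jB\big]. \tag{4.3}
$$
A bounded holomorphic function with zero boundary values on an interval vanishes identically. This proves the "if" part.

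Conversely, suppose that (4.3) vanishes for all $u,v$. Matrices vanishing almost everywhere form an ideal. So Proposition 4.2(b) gives $((K\Theta)^D-1)^j=0$ almost everywhere. The entries of this matrix depend only on the sequences of colours in $X$ and $Y$, so they vanish identically. ∎

## 5. The Casimir element

Let $\mathcal O=\mathbb C[[\epsilon]]$ and $\hat p=p+\epsilon\rho^\vee$. Let $\dot U$ be the idempotent form over $\mathcal O$ of the double in (B3). It has orthogonal idempotents $1_p$ for $p\in p_0+\mathsf R$, with
$$
\mathsf E_i1_p=1_{p+e_i}\mathsf E_i,\qquad \mathsf F_i1_p=1_{p-e_i}\mathsf F_i,\qquad [\mathsf E_i,\mathsf F_j]1_p=\delta_{ij}\big(q^{\langle\hat p-\rho,e_i\rangle}-q^{-\langle\hat p-\rho,e_i\rangle}\big)1_p.
$$
By the triangular decomposition, $\iota_p(a\otimes b)=b^-a^+1_p$ is an isomorphism from $\mathfrak B\otimes\mathfrak B\otimes\mathcal O$ onto $\dot U1_p$. There is an anti-involution $*$ that fixes $1_p$ and exchanges $a^+$ with $a^-$.

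### 5.1. The diamond gives a central element

Let $X$ have colours $i_1,\dots,i_n$ from left to right. Summing over the coordinates $y$ in the definition of $\Theta$ gives
$$
\Theta(X,\cdot)=(-1)^nq^{\frac12\sum_{a<b}\langle e_{i_a},e_{i_b}\rangle}S_{i_n}\cdots S_{i_1}. \tag{5.1}
$$
By (4.1), the points of $\Diamond_0$ may equally be ordered by $y$, so $\Theta$ is symmetric in $X$ and $Y$. With (5.1), this shows that its component $\Theta_\nu$ of degree $\nu$ lies in $\mathfrak B_\nu\otimes\mathfrak B_\nu$.

For $a\in\mathfrak B$, let $(\partial_i^\pm a)(X)$ be the value of $a$ on $X$ with one point of colour $i$ added. The point is added on the far right for $+$ and on the far left for $-$. Then $\partial_i^\pm S_j=\delta_{ij}$, and
$$
\partial_i^\pm(ab)=q^{\pm\frac12\langle e_i,\deg b\rangle}(\partial_i^\pm a)b+q^{\mp\frac12\langle e_i,\deg a\rangle}a\,\partial_i^\pm b. \tag{5.2}
$$
From (5.1) we read off
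$$
(\partial_i^+\otimes1)\Theta_{\nu+e_i}=-q^{\frac12\langle e_i,\nu\rangle}(1\otimes S_i)\Theta_\nu,\qquad(\partial_i^-\otimes1)\Theta_{\nu+e_i}=-q^{\frac12\langle e_i,\nu\rangle}\Theta_\nu(1\otimes S_i). \tag{5.3}
$$
Now commute $\mathsf F_i$ through a monomial in the $\mathsf E_j$ and compare with (5.2). For $a\in\mathfrak B_{\nu+e_i}$ this gives
$$
[a^+,\mathsf F_i]1_{p+e_i}=\big(q^{\kappa}\partial_i^+a-q^{-\kappa}\partial_i^-a\big)^+1_{p+e_i},\qquad \kappa=\big\langle\hat p+\tfrac12(\nu+e_i),e_i\big\rangle. \tag{5.4}
$$

Put $\mathsf g(p)=q^{-|\hat p|^2/2}$, and define a multiplier $\mathsf C$ of $\dot U$ by
$$
\mathsf C1_p=\sum_\nu\mathsf g(p+\nu)\mathsf g(p)\,\iota_p(\Theta_\nu).
$$

**Lemma 5.1.** *$\mathsf C$ is central. Moreover, $((K\Theta)^D-1)^j=0$ if and only if $(\mathsf C^D-1)^j1_p\in\epsilon\dot U$ for all $p$.*

*Proof.* By (5.4), the component of $(\mathsf C\mathsf F_i-\mathsf F_i\mathsf C)1_{p+e_i}$ in $\mathfrak B_\nu\otimes\mathfrak B_{\nu+e_i}$ is
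$$
\begin{aligned}
&\mathsf g(p)\mathsf g(p+\nu)(1\otimes S_i)\Theta_\nu-\mathsf g(p+e_i)\mathsf g(p+\nu+e_i)\Theta_\nu(1\otimes S_i)\\
&\qquad+\mathsf g(p)\mathsf g(p+\nu+e_i)\big((q^\kappa\partial_i^+-q^{-\kappa}\partial_i^-)\otimes1\big)\Theta_{\nu+e_i}.
\end{aligned}
$$
It vanishes by (5.3), because
$$
\mathsf g(p+\nu+e_i)\,q^{\kappa+\frac12\langle e_i,\nu\rangle}=\mathsf g(p+\nu),\qquad \mathsf g(p)\,q^{-\kappa+\frac12\langle e_i,\nu\rangle}=\mathsf g(p+e_i).
$$
Since $\Theta$ is symmetric, $\mathsf C$ is fixed by $*$. So it also commutes with $\mathsf E_i$.

By centrality, $\mathsf C\,b^-a^+1_p=b^-(\mathsf C1_{p+\deg a})a^+1_p$. Under the maps $\iota_p$, multiplication by $\mathsf C$ therefore corresponds to left multiplication by the matrix $\mathsf g\Theta\mathsf g$. At $\epsilon=0$ we have $\mathsf g^2=K$, so this matrix is conjugate to $K\Theta$. ∎

### 5.2. A trace formula

Let $\int a$ denote the coefficient of $T$ in $a\in\mathfrak B$. Define $\mathrm t:\dot U\to\mathcal O$ by $\mathrm t(b^-a^+1_p)=\int a\int b$.

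**Lemma 5.2.** *The functional $\mathrm t$ is a trace. The pairing $(x,y)\mapsto\mathrm t(xy)$ on $1_p\dot U1_p$ is perfect over $\mathcal O$.*

*Proof.* Apply $\partial_i^+$ to $S_iT=0=TS_i$. By (5.2),
$$
S_i\,\partial_i^+T=-q^{\frac12\langle e_i,\nu_0+e_i\rangle}T,\qquad(\partial_i^+T)S_i=-q^{-\frac12\langle e_i,\nu_0+e_i\rangle}T.
$$
These are equal by (2.1), and they are non-zero. Since $\mathfrak B_{\nu_0-e_i}$ is one-dimensional, we get $\int S_ib=\int bS_i$ for all $b$.

Hence $\mathrm t(\mathsf F_ix)=\mathrm t(x\mathsf F_i)$, because the commutator (5.4) never has top degree. Applying $*$ gives the same identity for $\mathsf E_i$. It holds for $1_p$ because $\mathrm t$ vanishes on elements of non-zero weight. So $\mathrm t$ is a trace.

Take $a,b\in\mathfrak B_\nu$ and $a',b'\in\mathfrak B_{\nu'}$, and consider $\mathrm t(b'^-a'^+b^-a^+1_p)$. Commutators lower degrees. So this number vanishes if $\langle\nu+\nu'-\nu_0,\rho^\vee\rangle<0$, and it equals $\int a'a\int bb'$ if $\langle\nu+\nu'-\nu_0,\rho^\vee\rangle=0$. The Gram matrix is thus block triangular. Its diagonal blocks are constant, and they are invertible by (B2). ∎

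Let $M_p=\dot U1_p/\sum_i\dot U\mathsf E_i1_p$ be the Verma module. It is free over $\mathcal O$, and $1_{p-\nu}M_p$ has rank $\dim\mathfrak B_\nu$. The element $\mathsf C$ acts on $M_p$ by $q^{-|\hat p|^2}$.

By (2.3), the order of vanishing of $\mathsf s(\hat p)$ at $\epsilon=0$ is
$$
o(p)=\#\{\beta>0:\ q^{2\ell_\beta\langle p,\beta\rangle}=1,\ q^{2\langle p,\beta\rangle}\ne1\}.
$$

**Lemma 5.3.** *Over the fraction field of $\mathcal O$, the algebra $\dot U$ is $\bigoplus_p\operatorname{End}M_p$, and*
$$
\mathrm t=\sum_p\frac{\operatorname{tr}_{M_p}}{\mathsf s(\hat p)}. \tag{5.5}
$$
*The central idempotent $\mathsf z_p$ of $M_p$ lies in $\epsilon^{-o(p)}\dot U$.*

*Proof.* Work over any extension of the fraction field. By (B2), a non-zero submodule of $M_p$ contains $T^-v$, where $v$ is the generator. By (2.4) it then contains $v$. So the $M_p$ are absolutely simple, and they are pairwise non-isomorphic.

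By the density theorem, $1_{p'}\dot U1_{p''}$ maps onto $\bigoplus_p\operatorname{Hom}(1_{p''}M_p,1_{p'}M_p)$. Both spaces have dimension $\sum_p\dim\mathfrak B_{p-p'}\dim\mathfrak B_{p-p''}$. This proves the first claim, and shows that $\mathrm t$ is a combination of the $\operatorname{tr}_{M_p}$.

The element $T^+T^-1_p$ acts by zero on $M_{p'}$ for $p'\ne p$. Its trace on $M_p$ is $\mathsf s(\hat p)$, while $\mathrm t(T^+T^-1_p)=1$. This gives (5.5).

Finally, $\mathrm t(\mathsf s(\hat p)\mathsf z_px)=\operatorname{tr}_{M_p}x\in\mathcal O$ for all $x\in\dot U$. By Lemma 5.2, $\mathsf s(\hat p)\mathsf z_p$ lies in $\dot U$. ∎

### 5.3. The order of nilpotency

Let $d_0=\max\{o(p):p\in p_0+\mathsf R\}$. The next proof uses the fact that one function $\mathcal S$ gives both the denominators in (5.5) and the character of $M_p$.

**Proposition 5.4.** *In every sector, $d_0\le d$ and $((K\Theta)^D-1)^{d+1}=0$. If $d_0=d$, then $((K\Theta)^D-1)^d\ne0$.*

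*Proof.* Let $\varkappa(p)$ be the value of $\epsilon^{d_0}/\mathsf s(\hat p)$ at $\epsilon=0$. This function is not identically zero. Since $K^D=1$, the element $\mathsf C^D-1$ acts on $M_p$ by $-\frac{2\pi\mathrm iD}k\epsilon\langle p,\rho^\vee\rangle+O(\epsilon^2)$. Thus (5.5) gives
$$
\mathrm t\big((\mathsf C^D-1)^d1_p\big)=\Big(-\frac{2\pi\mathrm iD}k\Big)^d\epsilon^{d-d_0}\big(\Omega(p)+O(\epsilon)\big), \tag{5.6}
$$
where
$$
\Omega(p)=\sum_\nu\dim\mathfrak B_\nu\,\varkappa(p+\nu)\langle p+\nu,\rho^\vee\rangle^d .
$$

*Step 1: $\Omega$ is not identically zero.* By (2.1) and (2.3), $\mathsf s$ is invariant under translation by each $\ell_ie_i$. So is $\varkappa$. Hence it has a finite Fourier expansion
$$
\varkappa(p_0+\nu)=\sum_xa_x\,q^{2\langle x,\nu\rangle},\qquad x=\sum_ix_i\omega_i,\quad1\le x_i\le\ell_i,
$$
with some $a_x\ne0$. Consequently
$$
\Omega(p_0+\nu')=\sum_xa_x\,q^{2\langle x,\nu'\rangle}\,\Omega_x\big(\langle p_0+\nu',\rho^\vee\rangle\big),\qquad \Omega_x(y)=\sum_\nu\dim\mathfrak B_\nu\,q^{2\langle x,\nu\rangle}\big(y+\langle\nu,\rho^\vee\rangle\big)^d.
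$$
Distinct characters of $\mathsf R$ are linearly independent over the polynomials. So if $\Omega\equiv0$, then $\Omega_x\equiv0$ for some $x$.

Up to non-zero factors, the coefficients of $\Omega_x$ are the derivatives of orders $0,\dots,d$ of $\mathcal S(x+\epsilon\rho^\vee)$ at $\epsilon=0$. We would therefore have $o(x)\ge d+1$. This contradicts Lemma 2.1.

*Step 2: the upper bound.* The left side of (5.6) lies in $\mathcal O$. By Step 1, this forces $d_0\le d$. Lemma 5.3 then gives
$$
(\mathsf C^D-1)^{d+1}1_{p'}=\sum_p\big(q^{-D|\hat p|^2}-1\big)^{d+1}\mathsf z_p1_{p'}\in\epsilon^{d+1-d_0}\dot U\subset\epsilon\dot U.
$$

*Step 3: the lower bound.* If $d_0=d$, then by Step 1 the trace (5.6) is non-zero modulo $\epsilon$ for some $p$. So $(\mathsf C^D-1)^d1_p\notin\epsilon\dot U$.

Lemma 5.1 turns Steps 2 and 3 into the stated claims. ∎

**Proof of Theorem 1.1(ii).** Propositions 4.3 and 5.4 give $\mathcal N_E^{d+1}=0$ in every sector.

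Now take the sector with $m=0$ that contains $P=Q$. At $p=Q/\gamma=\rho-k\rho^\vee$ we have
$$
q^{2\langle p,\beta\rangle}=q^{2\langle\rho,\beta\rangle}=q^{|\beta|^2\langle\rho,\beta^\vee\rangle},
$$
which is an $\ell_\beta$-th root of unity. Hence $o(p)=d$, and so $d_0=d$. The same two propositions show that $\mathcal N_E^d\ne0$ on this sector for some $E$.

The matrices $K,\Theta,A_\tau,B$ are invariant under translations of $p$ by $D\mathsf R$. So (4.3) with $j=d$ is non-zero for free states $u$ of arbitrarily negative height. The heights in each $\mathcal H_E$ are bounded below. Therefore infinitely many $E$ contribute to (4.2) with $j=d$. ∎

## 6. W-algebra symmetry

The space $\mathcal F^\circ\cap\mathcal F_{P,m}$ is the product $\pi_{P+Q+m}\otimes\pi_{P+Q-m}$ of two Fock modules of the Heisenberg vertex algebra $\pi_0$. For real $s$ we have $\mathbf V_i(s,\theta)=|w|^2V_i(w)\tilde V_i(\bar w)$, where $V_i(w)$ is the chiral vertex operator from $\pi_\alpha$ to $\pi_{\alpha+\gamma e_i}$. Set
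$$
\mathcal W=\bigcap_i\ker\big(\operatorname{Res}_wV_i(w):\pi_0\to\pi_{\gamma e_i}\big).
$$
This vertex algebra contains the $W$-algebra of $\mathfrak g$ in its Miura realization [FB, Chapter 15]. Its central charge is $\mathbf c$, and the lowest weight of $\pi_\alpha$ is $\Delta_\alpha$. We transport the action of $\mathcal W\otimes\mathcal W$ from $\mathcal F^\circ$ to $\mathcal H_{\rm fin}$ through a deformation that removes the Jordan blocks.

### 6.1. Deformed eigenvectors

In this section $\epsilon$ is a complex parameter. Replace $P$ by $P+\epsilon\rho^\vee/\gamma$, both in $H_0$ and in the action of $\mathcal W\otimes\mathcal W$. Up to a scalar $O(\epsilon^2)$, which we drop, $H_0$ becomes $H_0^\epsilon=H_0+\epsilon\mathsf h$. Each $\mathbf V_i$ is multiplied by $|w|^\epsilon$.

The operators $H^\epsilon=H_0^\epsilon+V$ form a holomorphic family of type (B) [K, Chapter VII]. So $\Pi_E$ extends to a holomorphic family of projections $\Pi_E(\epsilon)$ near $0$.

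For a free state $v$ of energy $E$, put
$$
Uv=\sum_{n\ge0}(-1)^nR_0(E-n\epsilon)V\cdots R_0(E-2\epsilon)VR_0(E-\epsilon)Vv.
$$
For large $n$ the $n$-th resolvent acts where $H_0\ge n^2/C$. By Lemma 3.1, the series converges in the form domain to a meromorphic function of $\epsilon\in\mathbb C$. By construction $H^\epsilon U=UH_0^\epsilon$.

Let $\mathcal M$ be the tensor product of $\mathcal F^\circ$ with the field of meromorphic germs at $\epsilon=0$. It is a $\mathcal W\otimes\mathcal W$-module. Define
$$
\mathcal L=\{v\in\mathcal M:\ Uv\text{ is holomorphic at }0\}.
$$
The map $U$ is injective, being unitriangular. By a dimension count, it maps the part of $\mathcal M$ of free energy $E$ onto the meromorphic sections of the range of $\Pi_E(\epsilon)$. Hence
$$
\mathcal L/\epsilon\mathcal L\to\mathcal H_{\rm fin},\qquad v\mapsto(Uv)(0), \tag{6.1}
$$
is an isomorphism. The operators $e^{\pm tH^\epsilon}$ are holomorphic on the finite-dimensional range of $\Pi_E(\epsilon)$, so we also have $e^{tH_0^\epsilon}\mathcal L=\mathcal L$.

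### 6.2. Smooth cutoffs

A *cutoff* is a smooth radial function $\chi$ with compact support in the open unit disc that equals $1$ near $0$. For $\operatorname{Re}\epsilon$ large, define $U_\chi v$ through its matrix elements by
$$
U_\chi v=\sum_n\frac{(-1)^n}{n!}\sum_{i_1,\dots,i_n}\int_{\mathbb C^n}\prod_a\big(\mu_{i_a}\chi(w_a)V_{i_a}(w_a)\tilde V_{i_a}(\bar w_a)\,d^2w_a\big)\,v,
$$
where the product is radially ordered. With the indicator of the unit disc in place of $\chi$, the radial integrals give $Uv$.

Suppose that $\chi$ is supported in $|w|\le e^{-t}$ and equals $1$ on $|w|\le e^{-t'}$. Splitting the integrals at $|w|=e^{-t'}$ gives
$$
U_\chi v=e^{-tH_0^\epsilon}\,\mathsf S(\epsilon)\,Ue^{t'H_0^\epsilon}v. \tag{6.2}
$$
Here $\mathsf S(\epsilon)$ is the Dyson series on $[-t',-t]$ with potential $\chi(e^s)V$. Its blocks between the spaces $\mathcal F_{P,m}$ are bounded and entire in $\epsilon$. It is triangular, with injective diagonal blocks. Formula (6.2) continues $U_\chi v$ meromorphically to all $\epsilon$.

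**Lemma 6.1.** *If $v\in\mathcal L$, then each component of $U_\chi v$ has the form $e^{-tH_0^\epsilon}\psi(\epsilon)$, with $\psi$ an $\mathcal H$-valued function holomorphic at $0$. Conversely, if $v\in\mathcal M$ and $\langle u,U_\chi v\rangle$ is holomorphic at $0$ for all free states $u$, then $v\in\mathcal L$.*

*Proof.* The first claim is (6.2). For the second, suppose that $Ue^{t'H_0^\epsilon}v$ has a pole. Take a component of lowest height of its leading Laurent coefficient. By triangularity, it produces a pole in some $\langle u,U_\chi v\rangle$. ∎

### 6.3. A Ward identity

**Proposition 6.2.** *$\mathcal L$ is a $\mathcal W\otimes\mathcal W$-submodule of $\mathcal M$.*

*Proof.* Let $W=A_{(l)}$ be a mode of a field $A$ in the first copy of $\mathcal W$. The second copy is treated in the same way.

*Step 1: the commutator is a derivative.* We have
$$
[W,V_i(w)]=\sum_{j\ge0}\frac{\partial_w^jw^l}{j!}\,Y\big(A_{(j)}|\gamma e_i\rangle,w\big).
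$$
Modulo total derivatives, this is $w^l$ times the field of the vector $\sum_j\frac{(-L_{-1})^j}{j!}A_{(j)}|\gamma e_i\rangle$. By skew-symmetry, that vector is $-\operatorname{Res}_wV_i(w)A=0$. So $[W,V_i(w)]=\partial_wZ_i(w)$, where $Z_i$ is a finite combination of descendants of $V_i$ with Laurent polynomial coefficients.

*Step 2: integration by parts.* Let $u,v$ be free states and let $\operatorname{Re}\epsilon$ be large. A matrix element containing one $Z_i$ is a finite sum of functions of the type treated in Lemma A.1. So we may integrate by parts in principal value. This gives $\langle u,(WU_\chi-U_\chi W)v\rangle=\mathcal R[\chi]$, where
$$
\mathcal R[\chi']=\frac{(-1)^{n-1}}{(n-1)!}\sum_{i_1,\dots,i_n}\mu_{i_1}\cdots\mu_{i_n}\ \mathrm{p.v.}\!\int\partial\chi(w_n)\prod_{a<n}\chi'(w_a)\,\Big\langle u,(Z_{i_n}\tilde V_{i_n})(w_n)\prod_{a<n}(V_{i_a}\tilde V_{i_a})(w_a)\,v\Big\rangle .
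$$
The number $n$ is fixed by the charges of $u$ and $v$.

*Step 3: separating the origin.* Let $n_0\ge n$. Choose smooth radial functions $\phi_1,\dots,\phi_{n_0}$, each equal to $1$ on some annulus. Take their supports compact and disjoint, inside a punctured open disc on which $\chi=1$.

Any $n-1$ points miss one of these supports, so
$$
\prod_{j=1}^{n_0}\Big(1-\prod_{a<n}\big(1-\phi_j(w_a)\big)\Big)=0.
$$
Expanding this product yields
$$
\mathcal R[\chi]=\sum_{I\ne\emptyset}(-1)^{|I|+1}\mathcal R[\chi_I],\qquad\chi_I=\chi\prod_{j\in I}(1-\phi_j).
$$
Each $\chi_I$ vanishes near some circle $|w|=e^{-t}$. Thus $\chi_I=\chi^{\rm in}+\chi^{\rm out}$, where $\chi^{\rm in}$ is a cutoff supported inside this circle. The functions $\chi^{\rm out}$ and $\partial\chi$ are supported outside it.

The inner variables integrate to $U_{\chi^{\rm in}}v$. Hence $\mathcal R[\chi_I]$ is a sum of linear functionals applied to finitely many components of $e^{tH_0^\epsilon}U_{\chi^{\rm in}}v$. These functionals come from the outer variables and do not depend on $v$.

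They are bounded on $\mathcal F$ and holomorphic in $\epsilon$. To see this, put the outer fields in normal order. The map $\psi\mapsto\langle u,{:}\cdots{:}\,e^{-t\mathbf N}\psi\rangle$ is then the pairing with a coherent vector, modified by finitely many creation operators. The parameters of this vector decay like $(e^{-t}/|w_a|)^j$ in the mode number $j$. It is therefore a smooth $\mathcal F$-valued function of the outer points. To this function we apply a compactly supported distribution that is entire in $\epsilon$.

*Step 4: conclusion.* The identities of Steps 2 and 3 continue meromorphically to $\epsilon=0$. They extend by linearity to $v\in\mathcal M$, if we take $n_0$ large enough for all components of $v$.

Let $v\in\mathcal L$. By Lemma 6.1, each $\mathcal R[\chi_I]$ is holomorphic at $0$. So is $\langle u,WU_\chi v\rangle$, since it is a finite combination of matrix elements of $U_\chi v$ with coefficients polynomial in $\epsilon$. Hence $\langle u,U_\chi Wv\rangle$ is holomorphic at $0$ for every $u$. By Lemma 6.1 again, $Wv\in\mathcal L$. ∎

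**Proof of Theorem 1.1(iii).** By (6.1) and Proposition 6.2, $\mathcal H_{\rm fin}$ is a subquotient of the module $\mathcal M$. The relation $H^\epsilon U=UH_0^\epsilon$ gives $L_0+\tilde L_0=H-\frac12|Q|^2$. Similarly $L_0-\tilde L_0=\mathbf J$.

The construction restricts to the subspace of heights at least $h$. On this subspace $U$ does not change the component of height $h$. Taking that component is therefore a module map onto the sum of the Fock modules of height $h$. Its kernel consists of the vectors of greater height. This is the required filtration. ∎

## 7. Conformal bootstrap

In this section $\Lambda=\Lambda_\gamma$. The operator $H$ is symmetric for the bilinear form $(\cdot,\cdot)$. Hence so is $\Pi_E$, and the form is non-degenerate on $\mathcal H_E$.

**Proof of Theorem 1.1(iv).** Give the pieces $\mathcal P$ admissible metrics, and let $\mathcal A=\bigotimes_{\mathcal P}\mathcal A_{\mathcal P}\in\mathcal H^{\otimes2M}$. Write $\xi_j=e^{-t_j+\mathrm i\vartheta_j}$. By gluing and Proposition 3.2, the correlation function is a universal constant times the contraction of $\mathcal A$ with the kernels of
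$$
e^{rt_j/12}e^{-t_jH}e^{\mathrm i\vartheta_j\mathbf J},\qquad j=1,\dots,M.
$$

Insert (1.3), and split each $\mathcal H_E$ into eigenspaces of $\mathbf J$. On these,
$$
E-\tfrac r{12}=\Delta+\tilde\Delta-\tfrac{\mathbf c}{12},\qquad \mathbf J=\Delta-\tilde\Delta.
$$
By (ii), $e^{-t_j\mathcal N_E}$ is a polynomial of degree at most $d$ in $\log|\xi_j|$. This gives (1.4). Absolute convergence follows from (3.4), because the contraction is bounded by $\|\mathcal A\|$ times the product of the Hilbert–Schmidt norms.

It remains to describe the coefficients. Let $v$ run over a basis of free states of energy $E$ and definite spin. Then the $\Pi_Ev$ form a basis of $\mathcal H_E$, and the kernel of $\mathcal N_E^l\Pi_E$ is
$$
\sum_{v,v'}(\mathsf G_0^{-1}\mathsf G_l\mathsf G_0^{-1})_{vv'}\ \Pi_Ev\otimes\Pi_Ev',\qquad(\mathsf G_l)_{vv'}=(v,\mathcal N_E^l\Pi_Ev').
$$
The matrix $\mathsf G_l$ is the coefficient of $e^{-tE}(-t)^l/l!$ in the integrals (3.5). So each coefficient of (1.4) is a finite combination of products of the numbers $\mathcal A_{\mathcal P}(\Pi_{E_1}v_1,\dots,\Pi_{E_b}v_b)$.

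By (1.3), such a number is the coefficient of $e^{-\sum_jt_jE_j}$, with no power of the $t_j$, in
$$
\mathcal A_{\mathcal P}(e^{-t_1H}v_1,\dots,e^{-t_bH}v_b).
$$
Up to the factors $e^{rt_j/12}$, this is the amplitude of $\mathcal P$ with cylinders attached, evaluated on free states. The zero mode selects a single monomial in $\mu$, so it is a Coulomb gas integral. The coefficient in question is its finite part as the cylinders become infinite. ∎

**Proof of Theorem 1.1(v).** Give the unit disc a rotation invariant admissible metric. Let $\Psi$ be its amplitude with electric charges $\alpha_j$ at distinct points $z_j$, and put $P_0=\sum_j\alpha_j-Q$. Then $\Psi$ has $m=0$, and its charges lie in $P_0+\gamma\mathsf R_+$.

Its component of charge $P_0$ is the amplitude at $\mu=0$. This is a non-zero multiple of
$$
e^{\mathrm i\langle P_0,c\rangle}\prod_je^{\mathrm i\langle\alpha_j,\mathrm P\varphi(z_j)\rangle}, \tag{7.1}
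$$
where $\mathrm P\varphi$ is the harmonic extension of $\varphi$.

We use only the charges $\gamma e_1,\dots,\gamma e_r$ and $-\gamma\beta_{\max}$, where $\beta_{\max}$ is the highest root. Since $r\ge2$, each of them satisfies $\langle\alpha-Q,e_i\rangle\ge\gamma(k-2)>0$ for all $i$. They generate $\gamma\mathsf R=\Lambda^*$ as a semigroup.

We claim that, for fixed $P_0$, the functions (7.1) span a dense subspace of $\mathcal F_{P_0,0}$. By merging points, the closed span contains the functions (7.1) with arbitrary $\alpha_j\in\Lambda^*$. Since $\mathrm P\varphi(0)=0$, a charge at the origin removes the constraint on $\sum_j\alpha_j$. The resulting functions of $\varphi$ span a self-conjugate unital algebra of bounded functions that generates the $\sigma$-algebra. Such an algebra is dense.

Let $\psi\in\mathcal H_E$ be non-zero with $m=0$, and let $\psi_P$ be a component of lowest height. If $P_0=-P$, then $(\psi,\Psi)$ is a non-zero multiple of the pairing of $\psi_P$ with (7.1). By the claim, this is non-zero for some $\Psi$. Hence the vectors $\Pi_E\Psi$ span the part of $\mathcal H_E$ with $m=0$. The same holds for discs with the opposite boundary orientation.

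The proof of (ii) gives $\mathcal N_E^d\ne0$ on this part for some $E$. So there are two discs with $(\Psi',\mathcal N_E^d\Pi_E\Psi)\ne0$. Joining them by a cylinder gives a correlation function on the sphere whose expansion contains $(\log|\xi|)^d$. ∎

## Appendix A. Principal values

**Lemma A.1.** *Let $\mathsf D=\prod_{a<b}(w_a-w_b)$ and*
$$
F=\mathsf D^{-j}\prod_aw_a^{c_a}\bar w_a^{\tilde c_a}\prod_{a<b}|w_a-w_b|^{2g_{ab}},\qquad j\in\mathbb N_0,\quad c_a-\tilde c_a\in\mathbb Z,\quad\operatorname{Re}\tilde c_a\ge0,\quad\operatorname{Re}c_a\geq 0.
$$
*The distribution $|\mathsf D|^{2\zeta}F$ on $\mathbb C^n$, defined for large $\operatorname{Re}\zeta$, continues holomorphically to a neighbourhood of $\operatorname{Re}\zeta\ge0$. Its value $\mathrm{p.v.}\,F$ at $\zeta=0$ has the following properties.*

1. *It agrees with $F$ where $F$ is locally integrable.*
2. *It is unchanged if $|\mathsf D|^2$ is multiplied by a smooth positive function.*
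3. *If $\operatorname{Re}c_a\ge1$, then $\partial_{w_a}\mathrm{p.v.}\,F=\mathrm{p.v.}\,\partial_{w_a}F$.*

*Proof.* Resolve the divisor $\mathsf D\prod_aw_a=0$ to normal crossings [Hi]. In local coordinates $y$, the pullback of $|\mathsf D|^{2\zeta}F\,d^{2n}w$ is a smooth non-vanishing density, entire in $\zeta$, times
$$
\prod_ly_l^{A_l+n_l\zeta}\,\bar y_l^{\tilde A_l+n_l\zeta},\qquad n_l\ge0,\quad A_l-\tilde A_l\in\mathbb Z.
$$
The exponents $\tilde A_l$ are the same as for the function $\prod_a|w_a|^{2\tilde c_a}\prod_{a<b}|w_a-w_b|^{2g_{ab}}$, because $F$ differs from it by a rational function of the $w_a$. That function is locally integrable by Lemma 2.2, so $\operatorname{Re}\tilde A_l>-1$.

The identity
$$
y^A\bar y^{\tilde A}=\frac{\bar\partial^N\big(y^A\bar y^{\tilde A+N}\big)}{(\tilde A+1)\cdots(\tilde A+N)},
$$
with $N$ large, now gives the continuation, with no pole in $\operatorname{Re}\zeta\ge0$.

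Properties 1 and 2 follow by letting $\zeta\to0$. For property 3, differentiating $|\mathsf D|^{2\zeta}$ produces $\zeta$ times a sum of distributions of the same type. This term vanishes at $\zeta=0$. ∎
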